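\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\ov}{\overline}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\bf DECOUPLING WITHOUT SPRINKLING \\ AND THE CRITICAL WINDOW OF RANDOM INTERLACEMENTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that random interlacements on $\IZ^d$, $d\ge3$, are hypercontractive across annuli. If an event $A$ is determined in a large box of radius $L$, and an event $A'$ outside the concentric box of radius $R$, then $\IP[A\cap A']\le(\IP[A]\,\IP[A'])^{1/p}$, where $p-1$ is of the order of a power of $L/R$. The events need not be monotone, the level is the same on both sides, and there is no error term. Renormalization can therefore be performed at one fixed level, including the critical level $u_*$ of the vacant set. We deduce that the usual finite-size criteria for the two phases fail at $u_*$, uniformly in the scale, and that on both sides of $u_*$ the correlation length is at least $c|u-u_*|^{-2/(d-2)}$. This is the exponent predicted in low dimension. We do not decide whether the vacant set percolates at $u_*$.
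\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article concerns the long range dependence of random interlacements on $\IZ^d$, $d\ge3$, and its effect on the percolation of the vacant set near the critical level. Since the first papers on the model \cite{Sz10}, \cite{SS09}, this dependence has been handled by ``sprinkling'': one decouples distant events at the price of a change of level, of an error term, and of a restriction to monotone events. Our main result is a decoupling inequality with none of these three features.

\medskip
Random interlacements at level $u>0$ form a Poisson cloud of doubly infinite random walk trajectories, with intensity proportional to $u$; see Section 1 for the definition. We write $\IP_u$ for their law, $n_x$ for the total number of visits of the trajectories to $x$, and $\cF_S$ for the $\sigma$-algebra generated by $n_x$, $x\in S$. The vacant set is $\cV=\{x;\,n_x=0\}$, and one sets
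\begin{equation}\label{0.1}
\eta(u)=\IP_u[\mbox{$0$ lies in an infinite component of $\cV$}],\qquad u_*=\inf\{u>0;\,\eta(u)=0\}.
\end{equation}
Sznitman \cite{Sz10} and Sidoravicius and Sznitman \cite{SS09} proved that $0<u_*<\infty$. Both phases are now well understood. Let $B_L$ be the box $[-L,L]^d\cap\IZ^d$, and consider the events
\begin{equation}\label{0.2}
\begin{split}
C_L=\{&\mbox{$\cV$ contains a path from $B_L$ to $\IZ^d\setminus B_{2L}$}\},\\
G_L=\{&\mbox{$\cV\cap B_L$ has a connected subset of diameter at least $L/5$, and any two}\\
&\mbox{such subsets of $\cV\cap B_{2L}$ are connected in $\cV\cap B_{4L}$}\}.
\end{split}
\end{equation}
By the work of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} and of Goswami, Rodriguez and Shulzhenko \cite{GRS},
\begin{equation}\label{0.3}
\lim_L\IP_u[C_L]=0\ \mbox{ for $u>u_*$},\qquad \lim_L\IP_u[G_L]=1\ \mbox{ for $u<u_*$}.
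\end{equation}
Much less is known at $u_*$ and close to $u_*$.

\medskip
The basic tool behind these results is a family of inequalities of the form
\begin{equation}\label{0.4}
\IP_u[A\cap A']\le\IP_{u'}[A]\,\IP_{u'}[A']+\mbox{error},
\end{equation}
for distant events which are both increasing or both decreasing, with $u'\ne u$. They were developed in \cite{Sz10}, \cite{SS09}, \cite{Sz12}, and sharpened by Popov and Teixeira \cite{PT}; a conditional version is due to Alves and Popov \cite{AP}. For general events there are covariance bounds \cite{Sz10}, \cite{BGP}, but these are informative only when the ratio of distance to diameter grows like a power of the diameter. Non-monotone events such as $G_L$ have thus required special constructions; see \cite{DRS} and the discussion in Section 1.2 of \cite{GRS}. At $u_*$, moreover, any change of level takes one off the critical point.

\medskip
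Our main result, Theorem \ref{th2.1}, provides $\gamma>0$ and $c_0$, depending only on $d$, such that whenever $uL^{d-2}\ge1$ and $R\ge L$,
\begin{equation}\label{0.5}
\IP_u[A\cap A']\le\big(\IP_u[A]\,\IP_u[A']\big)^{1/p},\qquad p=1+c_0(L/R)^\gamma,
\end{equation}
for all $A\in\cF_{B_L}$ and $A'\in\cF_{\IZ^d\setminus B_R}$. For increasing events we also treat any number of boxes, with the optimal order for $p-1$, cf.~Theorem \ref{th3.1}. For Gaussian fields, inequalities of this type are classical consequences of Nelson's hypercontractivity \cite{Ne}; see also \cite{CDP}. They do not come for free here, because hypercontractivity fails on Poisson space, as shown by Surgailis \cite{Su}.

\medskip
With (\ref{0.5}), any local event which is sufficiently unlikely at one scale can be renormalized without changing the level, cf.~Proposition \ref{pr4.1}. We apply this near $u_*$. In Theorem \ref{th4.2} and Corollary \ref{co4.3} we find $\varepsilon>0$ and $L_0$ such that
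\begin{equation}\label{0.6}
\IP_{u_*}[C_L]>\varepsilon\ \mbox{ and }\ \IP_{u_*}[G_L^c]>\varepsilon,\quad\mbox{for all $L\ge L_0$}.
\end{equation}
Further, if the correlation length $\xi(u)$ is defined as the first $L\ge L_0$ for which one of the two probabilities, taken at level $u$, is at most $\varepsilon$, then
\begin{equation}\label{0.7}
\xi(u)\ge c\,|u-u_*|^{-2/(d-2)},\quad\mbox{for $u_*/2\le u\le2u_*$}.
\end{equation}
The exponent $2/(d-2)$ is the one predicted in low dimension by the extended Harris criterion of Weinrib \cite{We}, and the one found for the free field on the cable system in \cite{DPR}. For $d=3,4,5$ it exceeds the mean-field value $1/2$. The passage from a finite-size criterion to such a bound follows the idea of Chayes, Chayes, Fisher and Spencer \cite{CCFS}.

\medskip
The question of whether $\eta(u_*)=0$, recorded in \cite{SS09}, is not answered here. Its analogue for Bernoulli percolation was recently settled, see \cite{WY} and the references therein, by arguments which rely on independence. We only show that an upper bound matching (\ref{0.7}) would imply $\eta(u_*)=0$, together with a polynomial decay of the one-arm probability.

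\medskip
Let us explain why (\ref{0.5}) holds. The obstruction to hypercontractivity on Poisson space is that Poisson variables have tails lighter than exponential. But an observer who only sees the excursions of the trajectories through $B_L$ cannot distinguish a new trajectory from the return of an old one, and the number of returns has geometric tails. We split the trajectories which meet a larger box into independent batches, each containing about one trajectory. For a single batch, the joint law of the endpoints of the excursions at the two scales has a density with respect to the product of its marginals, and the above observation lets us show that this density is close to $1$ in $L^4$. Uniform convexity turns this into an inequality with constant exactly $1$, which then tensorizes over the batches. Interpolation and iteration over nested annuli produce the power of $L/R$.

\medskip
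Section 1 fixes notation and describes the Markov property of the excursions. Section 2 contains the proof of (\ref{0.5}), the main estimate being Proposition \ref{pr2.3}. Section 3 treats increasing events in many boxes. Section 4 is devoted to the renormalization and to (\ref{0.6}) and (\ref{0.7}).

\medskip
All constants are positive and depend on $d$ alone. Those written $c$ or $c'$ may differ from one occurrence to the next; all others keep their value.

\section{Notation and some facts about excursions}

We write $|\cdot|$ for the $\ell^\infty$-norm on $\IZ^d$, $B(x,r)$ for the corresponding closed ball, and $B_r=B(0,r)$. The radii $L$ and $R$ are positive integers unless otherwise stated. Let $P_x$ be the law of simple random walk $(X_n)$ started at $x$, and let $H_S$ and $T_S$ be the entrance time in $S$ and the exit time from $S$. For finite $S$, the equilibrium measure is $e_S(x)=1_{\{x\in S\}}P_x[X_n\notin S\mbox{ for all }n\ge1]$. Its total mass is $\capa(S)$, and $\ov e_S=e_S/\capa(S)$. We set
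\begin{equation}\label{1.1}
a_L(z,x)=P_z[H_{B_L}<\infty,\,X_{H_{B_L}}=x],\qquad h_L(x,z)=P_x[X_{T_{B_{2L}}}=z].
\end{equation}
The following estimates are classical; see Chapter 6 of \cite{LL}, and compare Lemma 2.2 of \cite{SS09}. For $L\ge1$, $z\notin B_{2L}$ and $x,x'\in B_L$,
\begin{align}
&cL^{d-2}\le\capa(B_L)\le c'L^{d-2},\label{1.2}\\
&c\,(L/|z|)^{d-2}\,\ov e_{B_L}(x)\le a_L(z,x)\le c'\,(L/|z|)^{d-2}\,\ov e_{B_L}(x),\label{1.3}\\
&P_z[H_{B_L}=\infty]\ge c,\label{1.4}\\
&h_L(x,z)\le c\,h_L(x',z).\label{1.5}
\end{align}

Let $W^*$ be the space of doubly infinite nearest neighbor trajectories modulo time-shift which visit each site finitely often, and $W^*_S$ the set of those meeting $S$. By Theorem 1.1 of \cite{Sz10} there is a $\sigma$-finite measure $\nu$ on $W^*$ with the following property. For every finite $S$ one has $\nu(W^*_S)=\capa(S)$. Under $\nu$ conditioned on $W^*_S$, the trajectory first enters $S$ at a point with law $\ov e_S$. Given this point, its future is a simple random walk, and its reversed past is an independent walk conditioned never to return to $S$.

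Under $\IP_u$, $\omega$ is a Poisson point process on $W^*$ with intensity $u\nu$. The variables $n_x$, the $\sigma$-algebras $\cF_S$ and the set $\cV$ are defined from $\omega$ as in the Introduction. We write $\IE_u$ for the expectation and $\|\cdot\|_p$ for $L^p$-norms.

\medskip
The {\em $L$-excursions} of a trajectory are its successive pieces which start at an entrance in $B_L$ and end at the next exit from $B_{2L}$. For a trajectory meeting $B_L$, the number $k$ of its $L$-excursions is dominated by a geometric variable, by (\ref{1.4}). Hence for a suitable $c_1$,
\begin{equation}\label{1.6}
\int_{W^*_{B_L}}e^{c_1k}\,d\nu\le\tfrac32\,\capa(B_L),\quad\mbox{for all $L\ge1$}.
\end{equation}
We attach three objects to the scale $L$:
\begin{itemize}
\item the $\sigma$-algebra $\cG_L$ generated by the point measure of all the $L$-excursions of $\omega$, with no record of the trajectories they belong to;
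\item the point measure $Z_L$ of the pairs (initial point, final point) of these excursions;
\item the $\sigma$-algebra $\cH_L$ generated by what remains of $\omega$ when each $L$-excursion is erased, apart from its two endpoints.
\end{itemize}
The variable $Z_L$ is measurable for both $\cG_L$ and $\cH_L$. When $R\ge3L$, each $L$-excursion is part of an $R$-excursion, so that
\begin{equation}\label{1.7}
\cF_{B_L}\subseteq\cG_L\subseteq\cG_R,\qquad\cF_{\IZ^d\setminus B_{2R}}\subseteq\cH_R\subseteq\cH_L.
\end{equation}
By the strong Markov property, the $L$-excursions are independent given $\cH_L$, and an excursion with endpoints $x,z$ is a {\em bridge}: a walk from $x$, stopped at $T_{B_{2L}}$, and conditioned to be at $z$ at that time. In particular,
\begin{equation}\label{1.8}
\IE_u[f\,|\,\cH_L]=\IE_u[f\,|\,Z_L],\quad\mbox{for integrable $\cG_L$-measurable $f$}.
\end{equation}

Finally, we compare two levels $u,v>0$. If $n=\omega(W^*_S)$, the law of the restriction of $\omega$ to $W^*_S$ under $\IP_v$ has density $(v/u)^ne^{-(v-u)\capa(S)}$ with respect to its law under $\IP_u$. The second moment of this density is $\exp\{(v-u)^2\capa(S)/u\}$, and the Cauchy--Schwarz inequality gives
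\begin{equation}\label{1.9}
\IP_v[A]^2\le\IP_u[A]\,\exp\{(v-u)^2\capa(S)/u\},\quad\mbox{for $A\in\cF_S$, $S$ finite}.
\end{equation}

\section{Hypercontractivity across an annulus}

The aim of this section is the following theorem. Applied to indicator functions, it gives (\ref{0.5}).

\begin{theorem}\label{th2.1} $(d\ge3)$

\medskip
There exist $\gamma>0$ and $c_0$ such that for $u>0$ and $R\ge L\ge1$ with $uL^{d-2}\ge1$, and for all non-negative $f$ and $g$, measurable for $\cF_{B_L}$ and $\cF_{\IZ^d\setminus B_R}$ respectively,
\begin{equation}\label{2.1}
\IE_u[fg]\le\|f\|_p\,\|g\|_p,\quad\mbox{with $p=1+c_0(L/R)^\gamma$}.
\end{equation}
\end{theorem}

We start with a general lemma. If $\zeta,\zeta'$ are random variables with values in countable sets, their {\em mutual density} is the density $D$ of their joint law with respect to the product of their laws. We write $E^\otimes$ for the expectation under this product.

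\begin{lemma}\label{le2.2}
Assume that $E^\otimes[(D-1)^4]\le3^{-4}$, and let $(\zeta_i,\zeta_i')$, $1\le i\le M$, be independent copies of $(\zeta,\zeta')$. Then for all bounded non-negative $f$ and $g$,
\begin{equation}\label{2.2}
E[f(\zeta_1,\dots,\zeta_M)\,g(\zeta'_1,\dots,\zeta'_M)]\le\|f\|_{4/3}\,\|g\|_{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
We use the following form of the uniform convexity of $L^p$, due to Ricard and Xu \cite{RX}: on any probability space, for $1<p\le2$,
\begin{equation}\label{2.3}
(Ef)^2+(p-1)\,\|f-Ef\|_p^2\le\|f\|_p^2.
\end{equation}
Let first $M=1$. The integral of $D-1$ in either variable vanishes. H\"older's inequality therefore gives
\[
\begin{split}
E[f(\zeta)g(\zeta')]&=Ef\,Eg+E^\otimes[(f-Ef)(g-Eg)(D-1)]\\
&\le Ef\,Eg+\tfrac13\,\|f-Ef\|_{4/3}\,\|g-Eg\|_{4/3}.
\end{split}
\]
By the Cauchy--Schwarz inequality in $\mathbb R^2$ and (\ref{2.3}) with $p=4/3$, this is at most $\|f\|_{4/3}\|g\|_{4/3}$.

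For general $M$, condition on the first $M-1$ pairs and apply the case $M=1$ to the last one. This replaces $f$ and $g$ by their $L^{4/3}$-norms in the last variable, and (\ref{2.2}) follows by induction.
\end{proof}

We now consider $R\ge3L$ and $m\in[\frac12,1]$, and write
\begin{equation}\label{2.4}
\rho=(L/R)^{d-2}.
\end{equation}
A {\em batch} is a list of independent trajectories with law $\nu$ conditioned on $W^*_{B_R}$, whose length is an independent Poisson variable of mean $m$. Going through the trajectories in the order of the list, we record the endpoints of the successive $L$-excursions. This gives a finite, possibly empty, word
\[
\zeta=\big((x_1,z_1),\dots,(x_k,z_k)\big).
\]
It is essential that $\zeta$ does not indicate where one trajectory ends and the next one begins. The $R$-excursions define in the same way a word $\zeta'$, of length $k'$.

\begin{proposition}\label{pr2.3} $(d\ge3)$

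\medskip
When $\rho\le c$, the mutual density of $\zeta$ and $\zeta'$ satisfies
\begin{equation}\label{2.5}
E^\otimes[(D-1)^4]\le c'\rho.
\end{equation}
\end{proposition}

\begin{proof}
We use $\zeta,\zeta'$ also for the values of the two words, so that $D=P(\zeta\,|\,\zeta')/P(\zeta)$. A non-empty word $\zeta$ is given the weight
\begin{equation}\label{2.6}
w(\zeta)=\ov e_{B_L}(x_1)\,h_L(x_1,z_1)\prod_{i=2}^ka_L(z_{i-1},x_i)\,h_L(x_i,z_i).
\end{equation}
By (\ref{1.4}), the words of length $k$ have total weight at most $(1-c)^{k-1}$. By the lower bound in (\ref{1.3}), $\ov e_{B_L}(x)\le c\,a_L(z,x)$ when $|z|=2L+1$. Hence
\begin{equation}\label{2.7}
\sum_{\zeta\ne\emptyset}w(\zeta)\le c,\qquad\mbox{and}\qquad w(\zeta^1)\cdots w(\zeta^j)\le c^{\,j-1}w(\zeta),
\end{equation}
whenever $\zeta$ is the concatenation of the non-empty words $\zeta^1,\dots,\zeta^j$.

\medskip
We first bound $P(\zeta)$ from below. Any non-empty word of positive weight, however long, can be produced by a batch consisting of one trajectory. With (\ref{1.2}) and (\ref{1.4}),
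\begin{equation}\label{2.8}
P(\zeta)\ge me^{-m}\,\frac{\capa(B_L)}{\capa(B_R)}\,w(\zeta)\,P_{z_k}[H_{B_L}=\infty]\ge c\rho\,w(\zeta).
\end{equation}

We next bound $P(\zeta\,|\,\zeta')$ from above. Given $\zeta'$, the $k'$ $R$-excursions of the batch are independent bridges, and $\zeta$ is the concatenation of the words they produce. Consider a bridge from $v$ to $y$, where $|v|=R$ and $|y|=2R+1$. The probability that it produces a given non-empty word $\zeta$ is at most
\begin{equation}\label{2.9}
a_L(v,x_1)\,h_L(x_1,z_1)\prod_{i=2}^ka_L(z_{i-1},x_i)\,h_L(x_i,z_i)\;\frac{h_R(z_k,y)}{h_R(v,y)}\le c\rho\,w(\zeta).
\end{equation}
Here we used (\ref{1.3}) for the first factor, and (\ref{1.5}) at scale $R$ for the last one.

To produce a word of length $k\ge1$, one must select $j\ge1$ of the $k'$ bridges and cut the word into $j$ non-empty pieces. So (\ref{2.7}) and (\ref{2.9}) yield
\[
P(\zeta\,|\,\zeta')\le w(\zeta)\sum_{j\ge1}\binom{k'}{j}\binom{k-1}{j-1}(c\rho)^j.
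\]
We divide by (\ref{2.8}) and put $i=j-1$. For $k\ge1$ this gives
\begin{equation}\label{2.10}
D\le c\,k'\sum_{i\ge0}\frac{(c\rho\,kk')^i}{(i!)^2}\le c\,k'e^{2\sqrt{c\rho kk'}}\le c\,k'e^{\sqrt{c\rho}\,(k+k')}.
\end{equation}

The number of trajectories of the batch which meet $B_L$ is a Poisson variable of mean $m_1=m\,\capa(B_L)/\capa(B_R)\le c\rho$. With (\ref{1.6}) at the scales $L$ and $R$, we get
\begin{equation}\label{2.11}
E[e^{c_1k},\,k\ge1]\le e^{m_1/2}-e^{-m_1}\le c\rho,\qquad E[e^{c_1k'}]\le e^{1/2}.
\end{equation}
Under the product law $k$ and $k'$ are independent. For small $\rho$, (\ref{2.10}) and (\ref{2.11}) thus imply
\begin{equation}\label{2.12}
E^\otimes[(D-1)^4,\,k\ge1]\le E^\otimes[1+D^4,\,k\ge1]\le c\rho.
\end{equation}

There remains the empty word. We have $1-P(\emptyset)\le m_1\le c\rho$, and $1-P(\emptyset\,|\,\zeta')\le c\rho k'$ by (\ref{2.7}) and (\ref{2.9}). For small $\rho$ it follows that $|D-1|\le c\rho(1+k')$ on $\{k=0\}$. By (\ref{2.11}), this event contributes at most $c\rho^4$ to (\ref{2.5}).
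\end{proof}

The two previous results combine into a hypercontractive bound at a fixed ratio of scales.

\begin{proposition}\label{pr2.4} $(d\ge3)$

\medskip
There is an integer $K\ge3$ such that when $uL^{d-2}\ge1$, for every $\cG_L$-measurable $f\in L^{4/3}(\IP_u)$,
\begin{equation}\label{2.13}
\big\|\,\IE_u[f\,|\,\cH_{KL}]\,\big\|_4\le\|f\|_{4/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $R=KL$. We choose $K$ so large that Proposition \ref{pr2.3} applies with $c'\rho\le3^{-4}$, and that $\capa(B_{KL})\ge L^{d-2}$ for all $L$. Then $N=u\,\capa(B_R)\ge1$. With $M=\lceil N\rceil$ and $m=N/M\in[\frac12,1]$, the restriction of $\omega$ to $W^*_{B_R}$ has the law of the superposition of $M$ independent batches. In this construction $Z_L$ is a function of $\zeta_1,\dots,\zeta_M$, and $Z_R$ is a function of $\zeta'_1,\dots,\zeta'_M$.

It suffices to consider bounded $f\ge0$. Put $g=\IE_u[f\,|\,\cH_R]$ and $\tilde f=\IE_u[f\,|\,\cH_L]$. By (\ref{1.7}) and (\ref{1.8}), $g$ is a function of $Z_R$, $\tilde f$ is a function of $Z_L$, and $g$ is $\cH_L$-measurable. Lemma \ref{le2.2} now gives
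\[
\|g\|_4^4=\IE_u[fg^3]=\IE_u[\tilde fg^3]\le\|\tilde f\|_{4/3}\,\|g^3\|_{4/3}\le\|f\|_{4/3}\,\|g\|_4^3,
\]
which is (\ref{2.13}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2.1}]
For $i\ge0$, let $T_i$ be the operator $\IE_u[\,\cdot\,|\,\cH_{K^{i+1}L}]$ acting on $\cG_{K^iL}$-measurable functions. By (\ref{1.7}) and (\ref{1.8}), its values are functions of $Z_{K^{i+1}L}$, hence $\cG_{K^{i+1}L}$-measurable. These operators can thus be composed, and by the tower property
\begin{equation}\label{2.14}
T_{j-1}\cdots T_0f=\IE_u[f\,|\,\cH_{K^jL}].
\end{equation}
Each $T_i$ is a contraction from $L^1$ to $L^1$, from $L^{4/3}$ to $L^4$, and from $L^\infty$ to $L^\infty$. Since $|T_if|\le T_i|f|$, this also holds for complex functions. By the Riesz--Thorin theorem, for $0<s\le\frac14$,
\begin{equation}\label{2.15}
\mbox{$T_i$ is a contraction from $L^{1/(1-s)}$ to $L^{1/(1-3s)}$, and from $L^{1/(3s)}$ to $L^{1/s}$}.
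\end{equation}
Let $n\ge0$ and $s_n=3^{-n}/4$. Starting in $L^{1/(1-s_n)}$, we reach $L^4$ after $n+1$ applications of the first part of (\ref{2.15}), and then $L^{1/s_n}$ after $n$ applications of the second part. So
\[
\big\|\,\IE_u[f\,|\,\cH_{K^{2n+1}L}]\,\big\|_{1/s_n}\le\|f\|_{1/(1-s_n)}.
\]
If $R\ge2K^{2n+1}L$, then $g$ is $\cH_{K^{2n+1}L}$-measurable. H\"older's inequality then yields (\ref{2.1}) for $p=1/(1-s_n)$, and a fortiori for every $p\ge1+3^{-n}$.

When $R\ge2KL$ we take the largest such $n$. Then $3^{-n}\le c(L/R)^\gamma$, with $\gamma=\log3/(2\log K)$. When $R<2KL$, a large enough $c_0$ ensures that $p\ge2$, and (\ref{2.1}) follows from the Cauchy--Schwarz inequality.
\end{proof}

Proposition \ref{pr2.4} also handles any number of concentric annuli, with an exponent which does not deteriorate.

\begin{corollary}\label{co2.5}
Assume that $ur_0^{d-2}\ge1$ and $r_i\ge3Kr_{i-1}$ for $1\le i\le n$. If $A_0\in\cF_{B_{r_0}}$ and $A_i\in\cF_{B_{r_i}\setminus B_{2Kr_{i-1}}}$ for $1\le i\le n$, then
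\begin{equation}\label{2.16}
\IP_u[A_0\cap\dots\cap A_n]\le\prod_{i=0}^n\IP_u[A_i]^{1/2}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\varphi_i=\IP_u[A_0\cap\dots\cap A_i\,|\,\cH_{Kr_i}]$, which is a function of $Z_{Kr_i}$. For $i\ge1$ the event $A_i$ belongs to $\cH_{Kr_{i-1}}$, so $\varphi_i=\IE_u[\varphi_{i-1}1_{A_i}\,|\,\cH_{Kr_i}]$. The function $\varphi_{i-1}1_{A_i}$ is $\cG_{r_i}$-measurable. By (\ref{2.13}) and H\"older's inequality,
\[
\|\varphi_i\|_4\le\|\varphi_{i-1}1_{A_i}\|_{4/3}\le\|\varphi_{i-1}\|_4\,\IP_u[A_i]^{1/2}.
\]
The same holds for $i=0$ with $\varphi_{-1}=1$, and (\ref{2.16}) follows.
\end{proof}

\begin{remark}\label{re2.6} \rm ~

\medskip\noindent
1) Apply (\ref{2.1}) to $1+tf$ and $1\pm tg$, with $f,g$ bounded and centered, and expand to second order in $t$. After optimizing over the normalization of $f$ and $g$, one finds, under the assumptions of Theorem \ref{th2.1},
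\[
|\mathrm{Cov}(f,g)|\le c_0(L/R)^\gamma\,\mathrm{Var}(f)^{1/2}\,\mathrm{Var}(g)^{1/2}.
\]
This covariance bound depends on the two scales only through their ratio.

\medskip\noindent
2) Some lower bound on $u$ is needed. The event $A=\{n_0>0\}$ is contained in the event $A'$ that some $x$ with $|x|=R+1$ is visited. For fixed $R$ and $u\to0$, both have probability of order $u$, so (\ref{0.5}) fails for every $p<2$. \hfill$\square$
\end{remark}

\section{Increasing events in many boxes}

For increasing functions of the vacant set, a different argument gives the optimal order of $p-1$, for any number of boxes and any level. That monotonicity restores a form of hypercontractivity on Poisson space was observed by Nourdin, Peccati and Yang \cite{NPY}. Our proof is in the spirit of Neveu's martingale proof \cite{Nv} of Nelson's theorem.

We consider $x_1,\dots,x_n\in\IZ^d$ at mutual distances at least $10L$, and set
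\begin{equation}\label{3.1}
S_i=B(x_i,L),\qquad\rho_{ij}=\big(L/|x_i-x_j|\big)^{d-2},\qquad\lambda=\max_i\sum_{j\ne i}\rho_{ij}.
\end{equation}

\begin{theorem}\label{th3.1} $(d\ge3)$

\medskip
There is a constant $c_2$ such that for $u>0$ and non-negative increasing functions $f_i$ of $\cV\cap S_i$,
\begin{equation}\label{3.2}
\IE_u\Big[\prod_{i=1}^nf_i\Big]\le\prod_{i=1}^n\|f_i\|_p,\quad\mbox{with $p=1+c_2\lambda$}.
\end{equation}
\end{theorem}

The proof rests on an estimate for a single trajectory.

\begin{lemma}\label{le3.2}
Let $i\ne j$. For $l=i,j$, let $\alpha_l\ge0$ be a function on $W^*$ which depends only on the set of sites of $S_l$ visited by the trajectory, and vanishes when this set is empty. Then
\begin{equation}\label{3.3}
\int\alpha_i\alpha_j\,d\nu\le c_3\,\rho_{ij}\Big(\int\alpha_i^2\,d\nu\Big)^{1/2}\Big(\int\alpha_j^2\,d\nu\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
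Let $k_l$ be the number of excursions of the trajectory from $S_l$ to the complement of $B(x_l,2L)$. This number is invariant under time reversal. We claim that
\begin{equation}\label{3.4}
\int_{W^*_{S_i}}\alpha_i^2\,\frac{k_j}{k_i}\,d\nu\le c\rho_{ij}\int\alpha_i^2\,d\nu.
\end{equation}
Together with the symmetric bound, this implies (\ref{3.3}): on $W^*_{S_i}\cap W^*_{S_j}$, write $\alpha_i\alpha_j=\alpha_i\sqrt{k_j/k_i}\cdot\alpha_j\sqrt{k_i/k_j}$ and use the Cauchy--Schwarz inequality.

To prove (\ref{3.4}), assume that $x_i=0$ and condition on the sequence of $L$-excursions, which determines $\alpha_i$ and $k_i$. The rest of the trajectory consists of $k_i+1$ pieces, and each excursion counted in $k_j$ lies within one of them. It suffices to show that each piece contributes at most $c\rho_{ij}$ to the conditional mean of $k_j$.

For an unconditioned walk started at $z$, with $|z|=2L+1$, the mean of $k_j$ is at most $c\rho_{ij}$, by (\ref{1.3}) and (\ref{1.4}). The last piece is such a walk conditioned to avoid $B_L$, an event of probability at least $c$. The same is true of the reversed first piece, from its exit of $B_{2L}$ on.

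Any other piece is a walk from such a point $z$, conditioned to enter $B_L$ at a given point $x$, and stopped there. An excursion counted in $k_j$ ends at a point $z'\notin B_{2L}$, and $a_L(z',x)\le c\,a_L(z,x)$ by (\ref{1.3}). The strong Markov property at the end of each such excursion shows that the conditioning multiplies the mean by at most a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3.1}]
We may assume that the $f_i$ are strictly positive. Let $S$ be the union of the $S_i$. Let trajectories of $W^*_S$ arrive in time according to a Poisson process with intensity $dt\,\nu$, and let $V_t$ be the set of sites of $S$ not visited by those which have arrived by time $t$. This is a Markov chain on a finite set, and $V_u$ has the law of $\cV\cap S$ under $\IP_u$. Write $\mathcal L$ for its generator. For $V\subseteq S$ and $0\le t\le u$, define
\[
F_i(t,V)=E[f_i(V\cap V_{u-t})^p],\qquad\Phi(t,V)=\prod_iF_i(t,V)^{1/p}.
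\]
The two sides of (\ref{3.2}) are $E[\Phi(u,V_u)]$ and $\Phi(0,S)$. So it is enough to prove that $(\partial_t+\mathcal L)\Phi\le0$.

Fix $t$ and $V$, and for a trajectory $w$ put
\[
\alpha_i(w)=1-F_i(t,V\setminus\mathrm{range}(w))/F_i(t,V).
\]
Since $f_i$ is increasing, $0\le\alpha_i<1$, and Lemma \ref{le3.2} applies to these functions. The identity $(\partial_t+\mathcal L)F_i=0$ reads $\partial_tF_i=F_i\int\alpha_i\,d\nu$. Therefore
\begin{equation}\label{3.5}
(\partial_t+\mathcal L)\Phi=\Phi\int\Big(\frac1p\sum_i\alpha_i+\prod_i(1-\alpha_i)^{1/p}-1\Big)\,d\nu.
\end{equation}
By the binomial series, $(1-\alpha_i)^{1/p}\le1-\beta_i$, where
\[
\beta_i=\frac{\alpha_i}p+\frac{p-1}{2p^2}\,\alpha_i^2\le\frac{3\alpha_i}{2p}.
\]
Moreover $\prod_i(1-\beta_i)\le1-\sum_i\beta_i+\sum_{i<j}\beta_i\beta_j$. The integral in (\ref{3.5}) is thus at most
\[
-\frac{p-1}{2p^2}\sum_i\int\alpha_i^2\,d\nu+\frac9{4p^2}\sum_{i<j}\int\alpha_i\alpha_j\,d\nu\le\frac1{2p^2}\Big(\frac94\,c_3\lambda-(p-1)\Big)\sum_i\int\alpha_i^2\,d\nu,
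\]
where we used (\ref{3.3}) and $2ab\le a^2+b^2$. The choice $c_2=9c_3/4$ completes the proof.
\end{proof}

\begin{remark}\label{re3.3} \rm
For two boxes the order of $p-1$ cannot be improved. With $f_i=1_{\{S_i\subseteq\cV\}}$, (\ref{3.2}) says that $\capa(S_1\cup S_2)\ge2\,\capa(B_L)/p$. On the other hand, $2\,\capa(B_L)-\capa(S_1\cup S_2)=\nu(W^*_{S_1}\cap W^*_{S_2})\ge c\rho_{12}\,\capa(B_L)$ by (\ref{1.3}). \hfill$\square$
\end{remark}

\section{Renormalization at a fixed level and the critical window}

In this section we prove (\ref{0.6}) and (\ref{0.7}). We begin with a renormalization statement for an arbitrary local event.

Let $A\in\cF_{B_{4L}}$. A point $x\in L\IZ^d$ is called {\em bad} if the translate of $A$ by $x$ occurs, and {\em good} otherwise. A {\em bad chain} is a finite sequence of bad points in which consecutive points are at $\ell^\infty$-distance $L$. Its {\em span} is the distance between its first and last points.

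\begin{proposition}\label{pr4.1} $(d\ge3)$

\medskip
There exist $\varepsilon_0,\beta\in(0,1)$ such that if $uL^{d-2}\ge1$, $A\in\cF_{B_{4L}}$ and $\IP_u[A]\le\varepsilon_0$, then for all real $R\ge L$,
\begin{equation}\label{4.1}
\IP_u[\mbox{a bad chain of span at least $R$ starts in $B_{4R}$}]\le c\,e^{-c'(R/L)^\beta}.
\end{equation}
\end{proposition}

\begin{proof}
Fix an integer $K'$ with $c_0K'^{-\gamma}\le\frac13$, and set $\ell=7K'+10$ and $r_n=\ell^nL$. For $x\in r_n\IZ^d$, let $E_{n,x}$ be the event that a bad chain of span at least $r_n$ starts in $B(x,r_n)$. We may stop the chain when its span first equals $r_n$, so $E_{n,x}\in\cF_{B(x,7r_n)}$. Put $q_n=\IP_u[E_{n,0}]$.

Suppose that $E_{n+1,0}$ occurs, and take a corresponding chain of span exactly $r_{n+1}$. Reading it from each of its two ends, we see that $E_{n,x}\cap E_{n,x'}$ occurs for some $x,x'\in r_n\IZ^d\cap B_{3r_{n+1}}$ with $|x-x'|\ge(\ell-2)r_n$. The box $B(x',7r_n)$ then lies outside $B(x,7K'r_n)$. Theorem \ref{th2.1} applies with $p\le4/3$ and gives
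\begin{equation}\label{4.2}
q_{n+1}\le b\,q_n^{3/2},\quad\mbox{where $b=(7\ell)^{2d}$}.
\end{equation}
Since $q_0\le3^d\varepsilon_0$, we can choose $\varepsilon_0$ so that $b^2q_0\le e^{-1}$. Then $b^2q_n\le\exp\{-(3/2)^n\}$ for all $n$, by (\ref{4.2}).

If $r_n\le R<r_{n+1}$, the event in (\ref{4.1}) is covered by at most $(8\ell+3)^d$ of the events $E_{n,x}$. The claim follows with $\beta=\log(3/2)/\log\ell$.
\end{proof}

We apply this to the events $C_L$ and $G_L^c$ of (\ref{0.2}), which both belong to $\cF_{B_{4L}}$.

\begin{theorem}\label{th4.2} $(d\ge3)$

\medskip
There exist $\varepsilon\in(0,1)$, $L_0\ge3$ and $c_4$ such that for $u_*/2\le u\le2u_*$ and $L\ge L_0$,
\begin{align}
\IP_u[C_L]\le\varepsilon\quad&\mbox{implies}\quad u\ge u_*+c_4\,L^{-(d-2)/2},\label{4.3}\\
\IP_u[G_L^c]\le\varepsilon\quad&\mbox{implies}\quad u\le u_*-c_4\,L^{-(d-2)/2}.\label{4.4}
\end{align}
Under the assumption of {\rm(\ref{4.3})} one also has
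\begin{equation}\label{4.5}
\IP_u[C_R]\le c\,e^{-c'(R/L)^\beta},\quad\mbox{for all $R\ge10L$}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\varepsilon=\varepsilon_0^2/e$, and consider levels $v$ with $|v-u|\le c_4L^{-(d-2)/2}$. By (\ref{1.2}) we can choose $c_4$ so that $(v-u)^2\capa(B_{4L})\le u$ for all such $v$. We then choose $L_0$ so that $v\ge u_*/4$ and $vL^{d-2}\ge1$. By (\ref{1.9}), an event of $\cF_{B_{4L}}$ with $\IP_u$-probability at most $\varepsilon$ has $\IP_v$-probability at most $\varepsilon_0$. Proposition \ref{pr4.1} thus applies to it at each of these levels $v$.

\medskip
Take first $A=C_L$. Let $R\ge10L$, and consider a vacant path from $B_R$ to $\IZ^d\setminus B_{2R}$. Round the coordinates of its vertices down to multiples of $L$. Each resulting point $x$ is bad, because the path meets $B(x,L)$ and is not contained in $B(x,2L)$. After deleting consecutive repetitions, we obtain a bad chain of span at least $R/2$ which starts in $B_{2R}$. So (\ref{4.1}) gives (\ref{4.5}) at all the levels $v$, including $u$. In particular $\eta(v)=0$, whence $v\ge u_*$. The choice $v=u-c_4L^{-(d-2)/2}$ proves (\ref{4.3}).

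\medskip
Take now $A=G_L^c$, and work in the planar lattice $L\IZ^2\times\{0\}^{d-2}$. Consider a $*$-circuit of bad points which surrounds the origin, and let $r$ be its distance to the origin. It contains a bad chain of span at least $r$ which starts in $B_r$. By (\ref{4.1}) with $R=2^jL$ and the Borel--Cantelli lemma, $\IP_v$-almost surely there is no such circuit with $r$ large. Planar duality then provides an infinite self-avoiding nearest neighbor path of good points.

Each good point $x$ comes with a connected vacant subset of $B(x,L)$ of diameter at least $L/5$. If $x'$ is a good neighbor of $x$, both sets lie in $B(x,2L)$, so they are connected in $\cV$. Hence $\cV$ has an infinite component, and $v\le u_*$. The choice $v=u+c_4L^{-(d-2)/2}$ proves (\ref{4.4}).
\end{proof}

For $u_*/2\le u\le2u_*$, we define the correlation length by
\begin{equation}\label{4.6}
\xi(u)=\inf\big\{L\ge L_0;\ \min(\IP_u[C_L],\IP_u[G_L^c])\le\varepsilon\big\}.
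\end{equation}
It is finite for $u\ne u_*$, by (\ref{0.3}). Let $A_{x,L}$ be the event that $x$ is joined in $\cV\cap B(x,L)$ to a point at distance $L$ from $x$, and let $\pi(L)=\IP_{u_*}[A_{0,L}]$ be the critical one-arm probability.

\begin{corollary}\label{co4.3} $(d\ge3)$

\medskip\noindent
{\rm i)} The bounds {\rm(\ref{0.6})} and {\rm(\ref{0.7})} hold. More generally, for $u_*/2\le u\le2u_*$ and $L\ge L_0$,
\begin{equation}\label{4.7}
\min(\IP_u[C_L],\IP_u[G_L^c])\ge\varepsilon^2\exp\{-c\,(u-u_*)^2L^{d-2}\}.
\end{equation}
{\rm ii)} For $L\ge L_0$ and $|x|\ge10L(\log L)^{1/(d-2)}$,
\begin{equation}\label{4.8}
\IP_{u_*}[\mbox{$0$ and $x$ are connected in $\cV$}]\le\IP_{u_*}[A_{0,L}\cap A_{x,L}]\le c\,\pi(L)^2.
\end{equation}
{\rm iii)} If $\xi(u)\,(u-u_*)^{2/(d-2)}$ stays bounded as $u\downarrow u_*$, then for some $\alpha>0$ one has $\pi(L)\le L^{-\alpha}$ for all large $L$. In particular $\eta(u_*)=0$.
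\end{corollary}

\begin{proof}
i) Both (\ref{0.6}) and (\ref{0.7}) are immediate from (\ref{4.3}) and (\ref{4.4}). The bound (\ref{4.7}) follows from (\ref{0.6}) and from (\ref{1.9}) with $v=u_*$.

\medskip\noindent
ii) The first inequality is clear. On $C_L$, the event $A_{y,L}$ occurs for some $y$ with $|y|=L$. So $\pi(L)\ge cL^{-(d-1)}$ by (\ref{0.6}). Theorem \ref{th3.1} applies to the two increasing events in (\ref{4.8}), with $p-1\le c/\log L$. It gives the upper bound $\pi(L)^{2/p}\le\pi(L)^2\,\pi(L)^{-2(p-1)}\le c\,\pi(L)^2$.

\medskip\noindent
iii) Let $u_L=u_*+ML^{-(d-2)/2}$. By the assumption, $\limsup_L\xi(u_L)/L$ tends to $0$ as $M\to\infty$. By (\ref{4.4}), it is the probability of the crossing event which is at most $\varepsilon$ at scale $\xi(u_L)$. With (\ref{4.5}) we can therefore fix $M$ so that $\IP_{u_L}[C_L]\le\frac12$ for all large $L$. Applying (\ref{1.9}) to $C_L^c$, we find $\kappa<1$ such that $\IP_{u_*}[C_L]\le\kappa$ for all large $L$.

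The event $C_L$ belongs to $\cF_{B_{2L+1}\setminus B_{L-1}}$. Let $s_i=(10K)^is_0$, with $s_0$ large. Corollary \ref{co2.5} with $r_i=3s_i$ and $A_i=C_{s_i}$ gives $\pi(3s_n)\le\kappa^{(n+1)/2}$ for all $n$, and the claim follows.
\end{proof}

\begin{remark}\label{re4.4} \rm ~

\medskip\noindent
1) If $\eta(u_*)>0$, then by ergodicity an infinite component meets $B_{L/2}$ with $\IP_{u_*}$-probability tending to $1$. The first requirement in $G_L$ then holds with probability tending to $1$, and by (\ref{0.6}) the second one fails with probability at least $\varepsilon/2$ at every large scale. An infinite critical component, should it exist, would thus fail to be locally unique at all large scales. We have not been able to exclude this possibility.

\medskip\noindent
2) Theorem \ref{th2.1} gives no useful value for $\gamma$. By analogy with the Gaussian free field, one may expect that it holds with $\gamma=(d-2)/2$. One may also ask whether Theorem \ref{th3.1} remains true without monotonicity when $uL^{d-2}\ge1$. \hfill$\square$
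\end{remark}

\end{document}
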